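# Complete bounded embedded minimal surfaces and self-shrinkers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complete embedded minimal surfaces in a ball of $\mathbb R^3$, and in every sufficiently small ball of a Riemannian three-manifold. Consequently, every nonempty open subset of $\mathbb R^{n+1}$, $n\ge2$, contains a complete embedded minimal hypersurface and a complete embedded self-shrinker.

## 1. Introduction

Vieira and Zhou [VZ] proved that a properly immersed self-shrinker in $\mathbb R^{n+1}$ meets every hyperplane through the origin and every sphere $|x-v|^2=2n+|v|^2$. They obtained similar results in cylindrical Ricci solitons. Like the half-space theorem of Hoffman and Meeks, these results assume properness. Whether completeness and embeddedness suffice is the subject of two well-known problems.

**The embedded Calabi–Yau problem.** Calabi conjectured that complete minimal hypersurfaces are unbounded. Nadirashvili [N] found an immersed counterexample in $\mathbb R^3$, and Yau asked whether an embedded one exists. Complete embedded minimal surfaces are proper if they have finite topology (Colding–Minicozzi [CM]), or finite genus and countably many ends (Meeks–Pérez–Ros [MPR]). Aryan and McWeeney [AM] constructed complete, improperly embedded minimal hypersurfaces of dimension $n\ge3$. To my knowledge, no bounded embedded example was known in any dimension.

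**Cao's conjecture.** H.-D. Cao conjectured that complete self-shrinkers have polynomial volume growth; see [PR]. By Cheng–Zhou [CZ], this is equivalent to properness. Halldorsson's curves [H] give immersed counterexamples. To my knowledge, the embedded case was open.

We settle both problems. Write $B_r$ for the closed Euclidean ball of radius $r$ about $0$ in $\mathbb R^3$.

**Theorem 1.** *There is $\vartheta>0$ with the following property. Let $g$ be a smooth metric on $\mathbb R^3$ within $\vartheta$ of the Euclidean metric in $C^5$. Let $r<1$, and let $M$ be a $g$-minimal surface properly embedded in a neighborhood of $B_r$. Then $M$ can be smoothly approximated on $B_r$ by complete $g$-minimal surfaces properly embedded in the open unit ball.*

**Theorem 2.** *Let $n\ge2$.*

1. *Every nonempty open subset of $\mathbb R^{n+1}$, or of a Riemannian three-manifold, contains a complete connected embedded minimal hypersurface.*
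2. *Every nonempty open subset of $\mathbb R^{n+1}$, or of a soliton $\mathbb R^p\times S^k_{\sqrt{2(k-1)}}$ with $p\ge1$, $k\ge2$, contains a complete connected embedded self-shrinking hypersurface.*

*The examples are bounded and noncompact, hence not proper.*

Thus Cao's conjecture fails for embedded hypersurfaces in every dimension $n\ge 2$. In the half-space theorems above, "proper" cannot be replaced by "complete and embedded". We do not prescribe the topology of the examples.

One ingredient is a desingularization theorem without symmetry.

**Theorem 3.** *Let $\Sigma\to(N^3,g)$ be a closed immersed minimal surface with invertible Jacobi operator. Suppose its self-intersection set $\Gamma$ consists of disjoint circles, each with tubular coordinates $(x,y,\sigma)$ in which the surface is $\{xy=0\}$. Then its image is a Hausdorff limit of closed embedded minimal surfaces, with smooth multiplicity-one convergence off $\Gamma$.*

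Kapouleas [K] announced such a theorem under an additional nondegeneracy condition and outlined a proof. We give an independent proof in Section 5. He also observed there that triple points obstruct its application to the Calabi–Yau problem.

We get around this obstruction in Section 4. We bend a surface away from an obstacle and cancel the resulting mean curvature with many tiny trinoids. Their positions allow the intersections to be removed one sheet at a time.

Forcing completeness by a labyrinth goes back to Jorge–Xavier and Nadirashvili. Our ambient labyrinth is inspired by the complex hypersurfaces of Globevnik [G] and Alarcón–Globevnik–López. Extension across convex caps is borrowed from work of Alarcón and López. The hemisphere decomposition in Section 5 is an idea of Montiel and Ros [MR].

## 2. Reduction to extension across a cap

Let $C\subset B_1$ be compact and convex. A **$C$-surface** is a smooth closed embedded surface in $\mathbb R^3$, possibly disconnected, that is minimal in a neighborhood of $C$.

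The surface in Theorem 1 agrees near $B_r$ with a $B_r$-surface: cut it along a slightly larger transverse sphere and attach disjoint discs outside. We say that $M'$ *approximates $M$ on $C$* if it agrees near $C$ with the image of $M$ under a diffeomorphism as $C^\infty$-close to the identity as desired.

Fix $o$ with $99\le|o|\le100$, and put
$$\varphi(x)=\tfrac12|x-o|^2,\qquad a=\tfrac12100^2,\qquad Q=\{\varphi\le a\},$$
$$W=\{x:\varphi(x)-a\le|x-q|^2\text{ for some }q\in C\cap\partial Q\}.$$

**Proposition 4.** *Let $U$ be a neighborhood of $C\cap(Q\cup W)$. Every $(C\cap Q)$-surface can be approximated on $C\cap Q$ by $C$-surfaces $M'$ with $M'\cap C\subset U$.*

### Proof of Theorem 1

For a unit vector $e$, let $Q_e$ be the ball of radius $100$ containing $B_r$ and tangent to it at $re$.

*Extension.* Given a $B_r$-surface, choose finitely many $e_l$ so that it is minimal near $B_1\cap\bigcap_lQ_{e_l}$. Apply Proposition 4 successively with $C=B_1\cap\bigcap_{l>i}Q_{e_l}$ and $Q=Q_{e_i}$. This approximates it on $B_r$ by $B_1$-surfaces. In particular, we may assume $r\ge1/2$.

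*Obstacles.* Suppose $r'=r+\Delta\le1$. Let $\varphi$ correspond to $Q_e$, and put $K_e=B_{r'}\setminus\operatorname{int}Q_e$. For $x\in K_e$,
$$\tfrac{99}2|x-r'e|^2\le\varphi(r'e)-\varphi(x)\le101\Delta .$$
Thus $K_e$ lies within $\sqrt{3\Delta}$ of $r'e$, and $\varphi-a\le12\Delta$ on $W\cap B_{r'}$ whenever $C\subset B_{r'}$. On the other hand, $\varphi-a\ge37\Delta$ on
$$P_e=\{(r+\Delta/2)u:\ |u|=1,\ |u-e|\le\sqrt\Delta/2\}.$$
So $P_e$ misses $Q_e\cup W$.

If the $e_l$ are $8\sqrt\Delta$-separated, the $K_{e_l}$ are disjoint. Apply Proposition 4 successively with $C=B_{r'}\cap\bigcap_{l>i}Q_{e_l}$ and $Q=Q_{e_i}$. Step $i$ makes the surface miss $P_{e_i}$ and preserves its avoidance of the earlier obstacles. After extending again, we conclude:

> A $B_1$-surface can be approximated on $B_r$ by $B_1$-surfaces missing every $P_{e_l}$.

*The labyrinth.* A maximal $\sqrt\Delta/4$-separated subset of $S^2$ splits into $m$ classes that are each $8\sqrt\Delta$-separated, where $m$ is an absolute constant. Use these classes in $m$ consecutive shells of thickness $\Delta$.

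A path crossing this block starts in a direction within $\sqrt\Delta/4$ of some chosen $e$. If it misses $P_e$, it later has a direction more than $\sqrt\Delta/2$ from $e$. Its length is therefore at least $\sqrt\Delta/8$.

Use successive blocks with $\Delta_j=c/j^2$, where $m\sum\Delta_j=1-r$. Choose the approximations to converge rapidly enough that the surfaces converge smoothly, with multiplicity one, on compact subsets of the open ball, and stay a positive distance from each obstacle once it is introduced. The limit is minimal, is properly embedded in the open ball, and approximates $M$. It is complete because $\sum\sqrt{\Delta_j}=\infty$. ∎

### Proof of Theorem 2

In ambient dimension three, rescale a small coordinate ball, apply Theorem 1 to a minimal disc, and take a component. It is noncompact because $|x|^2$ is strictly convex on the ball.

In general, choose a compact group of isometries that preserves the potential $f$, fixes a point of the given open set, and has principal orbits of codimension three. Use $O(n-1)$ in $\mathbb R^{n+1}$. In $\mathbb R^p\times S^k$, use $O(p-1)\times O(k)$ if $p\ge2$, and $O(k-1)$ if $p=1$.

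Invariant $f$-minimal hypersurfaces correspond to minimal surfaces in the regular part of the quotient, with its metric multiplied by $e^{-f}$ times the orbit volume. Apply the three-dimensional case there, close to the image of the fixed point. The preimage is embedded, and it is complete because the orbits are compact. Take a component. The choices $f=0$ and $f=|x|^2/4$ give the two assertions. ∎

## 3. Removing the intersection of two pieces

We fix $\vartheta$ so small that the following hold.

- The function $|x|^2$ is strictly convex on $B_3$, so $B_3$ contains no closed minimal surface.
- Through each $q\in B_2$ and tangent to each plane, there is a minimal graph $D$ over a disc of radius $10$, depending smoothly on these data, with $C^2$ norm $O(\vartheta)$. Its Jacobi Dirichlet problem is invertible, and its Jacobi fields realize every $1$-jet at $q$.

The second statement follows from the implicit function theorem at a flat disc.

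We also use the following fact. If $J$ is a self-adjoint Schrödinger operator on a closed surface, and $\chi\ge0$ is nontrivial on every component, then $J+t\chi$ is invertible for some $t$. Indeed, its eigenvalues are strictly monotone in $t$ by unique continuation.

**Lemma 5.** *Let $X:\Sigma\to\mathbb R^3$ be a closed immersed surface, minimal near $C$. Let $A,B\subset\Sigma$ be disjoint compact subsurfaces on each of which $X$ is injective, with $B$ orientable. Suppose $X(A)\cap X(B)$ misses $X(\partial A\cup\partial B)$.*

*Then one can modify $\Sigma$ near this intersection, and perturb it arbitrarily little elsewhere, so that it remains minimal near $C$ and lies in any prescribed neighborhood of $X(\Sigma)$. Moreover, if a compact subsurface containing $A\cup B$ has no double points except those between $A$ and $B$, then its modification is embedded.*

*Proof.* Each component of $\Sigma$ has an open subset mapped away from $C$. Let $O$ be the union of such subsets.

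*Transversality.* Choose a potential $V$ supported in $O$ so that $u\mapsto H(u)+Vu$ has invertible linearization, where $H(u)$ is the mean curvature of the normal graph of $u$. For small $h$ supported in $O$, solve $H(u)+Vu=H(0)+h$. These perturbations remain minimal near $C$.

Their first-order values at two distinct points are independent. Otherwise, a nontrivial combination of the two Green functions would vanish on $O$, contradicting unique continuation. By compactness and Sard's theorem, we may make $A$ and $B$ transverse.

*An auxiliary manifold.* Identify $A$ and $B$ along their intersection curves and thicken the resulting complex. This gives a three-manifold $N$, locally diffeomorphic to $\mathbb R^3$, in which these curves are the only self-intersections of $\Sigma$. Orientability of $B$ gives the tubular coordinates required in Theorem 3.

We now make $\Sigma$ minimal in $N$. Adding a cutoff of $x\,b(y,\sigma)\,dy^2$ to the metric changes the mean curvature of $\{x=0\}$ by a nonzero multiple of $b$. It only multiplies the mean curvature of $\{y=0\}$ by a positive factor. Two such changes, with $x$ and $y$ interchanged, make both sheets minimal near the curves. A conformal change removes the remaining mean curvature.

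A further conformal change, vanishing to first order on $\Sigma$, adds a potential supported in $O$ and makes the Jacobi operator invertible. None of these changes occurs near the preimage of $C$.

Apply Theorem 3 and map back to $\mathbb R^3$. The last assertion holds because a local diffeomorphism that is injective on a compact set is injective near it. ∎

## 4. Proof of Proposition 4

Throughout this section, $\delta=1/10$.

### 4.1. A trinoid

**Lemma 6.** *Let $\gamma$ range over a compact subset of $(0,\pi/2)$. For small $t>0$ there are complete minimal surfaces $G\subset\mathbb R^3$, depending smoothly on $\gamma$, with three graphical ends and the following properties.*

1. *The limiting planes $\Pi_0,\Pi_1,\Pi_2$ are parallel to a common line. The angle between $\Pi_0$ and $\Pi_2$ is $2\gamma$, and that between $\Pi_1$ and $\Pi_2$ is $O(t)$. End $0$ has nonzero logarithmic growth.*
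2. *A circle $c$ containing no double point divides $G$ into an embedded part containing end $0$ and a part $E$ containing the other two ends. Every double point of $E$ pairs interior points of these two graphical ends.*
3. *The Jacobi operator $C^{2,\delta}_{1+\delta}(G)\to C^{0,\delta}_{\delta-1}(G)$ has a bounded right inverse. The subscript $\mu$ denotes the scale-invariant Hölder space with growth $r^\mu$.*

*Proof.* We use the spinor form of the Weierstrass representation. Put
$$u_0=(0,t),\quad u_2=(\cos\gamma-t\sin\gamma)(\cos\gamma,\sin\gamma),\quad u_1=(1,0)-u_2,$$
$$(A,B)=u_1+\frac{u_2}z+\frac{u_0}{z-1},\qquad X=\operatorname{Re}\int\big(A^2-B^2,\ i(A^2+B^2),\ 2AB\big)\,dz .$$
The residues of $A^2+B^2$ are $2u_2\cdot(u_1-u_0)=0$ and $2u_0\cdot(u_1+u_2)=0$. The other residues are real, so $X$ is well defined. For small $t$ it is an immersion whose Gauss map $B/A$ has degree two. Ends $0,1,2$ lie at $z=1,\infty,0$, and their normals are determined by the real vectors $u_0,u_1,u_2$. This gives (1).

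As $t\to0$, the immersion converges away from $z=1$ to a catenoid, and ends $1,2$ are uniformly graphical. In the variable $(z-1)/t$, a translate of $X/t$ converges to another catenoid, with waist $c=\{|z-1|=t\}$. For $\zeta=z-1$ we have, up to a constant,
$$X_1+iX_2=\bar\zeta+t^2/\zeta+O(|\zeta|^2+t|\zeta|),$$
with the corresponding derivative estimate. Hence the regions $|\zeta|\le t/2$ and $2t\le|\zeta|\le c_0$ are graphs, for a small fixed $c_0$. These descriptions give (2).

The operator in (3) is Fredholm, and its cokernel consists of Jacobi fields that are $O(r^{-1-\delta})$. Montiel and Ros [MR] proved that if the branch values of the Gauss map lie on a great circle, then every bounded Jacobi field is $\langle b,\nu\rangle$ for a constant vector $b$. Here there are only two branch values. On a catenoidal end, $\langle b,\nu\rangle=O(r^{-1-\delta})$ forces $b=0$. ∎

Rescale $G$ so that end $0$ has height $\pm\log r+\text{const}+O(1/r)$.

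### 4.2. Bending the surface

Let $M$ be the given $(C\cap Q)$-surface. Choose a compact convex neighborhood $C'\subset\operatorname{int}B_2$ of $C$, and $a_2>a$, so that $M$ is minimal near $C'\cap\{\varphi\le a_2\}$. We take $C'$ and $a_2$ as close to $C$ and $a$ as needed below. Choose a regular value $a_1\in(a,a_2)$ of $\varphi|_M$.

Keep $M$ up to slightly beyond level $a_1$. Continue it by the trace of an isotopy of its level curves on the spheres $\{\varphi=\text{const}\}$. Before level $a_2$, move all the curves to the side of the sphere opposite $C'$, and cap them off there.

The result is a closed embedded surface $S$. Between levels $a_1$ and $a_2$ it consists of annuli with coordinates $z=(\theta,\varphi)$, where $\theta\in\mathbb R/\mathbb Z$.

Write $g=dw^2+g_w$ in Fermi coordinates about $S$. Let $\mathcal M(w)$ be the divergence-form mean curvature operator for the graph of $w$. Its principal part is $\mathbf a(z,w,\nabla w):\partial^2w$, where
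$$\mathbf a(z,w,p)=\mathbf a_{g_w(z)}+O(|p|^2),\qquad \mathbf a_\kappa=\sqrt{\det\kappa}\;\kappa^{-1}.$$
Using a cutoff supported in $\operatorname{int}C'$, write
$$\mathcal M(0)=2\pi h+m_2 .$$
Here $m_2$ vanishes near $C$, and $h$ is compactly supported in the annuli and in $\operatorname{int}C'$. We will cancel $h$ with trinoids. Choose a potential $V$ supported off $C'$ so that $D\mathcal M(0)+V$ is invertible.

Let $d=N^{-4}$ with $N$ a large integer, and put $L=\log(1/d)$. Let $\Lambda$ be the lattice generated by $(1,d^{1/4})$ and $(0,1)$. Since $(1,0)\in d\Lambda$, the lattice $d\Lambda$ descends to the annuli. Let $z_j$ be its points within $d$ of $\operatorname{supp}h$. The shear ensures that
$$0<|z_j-z_l|\le CdL\quad\Longrightarrow\quad|\varphi(z_j)-\varphi(z_l)|\ge d^{5/4}.\tag{4.1}$$

Fix a cutoff $\chi(y)$ equal to $1$ for $|y|\le1/5$ and to $0$ for $|y|\ge1/4$. For a constant metric $\kappa$, put
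$$\rho_\kappa=\mathbf a_\kappa:\partial^2(\chi\log|y|_\kappa)\qquad(y\ne0).$$
It is supported in an annulus and has integral $-2\pi$. Extend it $\Lambda$-periodically, and let $\psi_\kappa$ be the periodic mean-zero solution of $\mathbf a_\kappa:\partial^2\psi_\kappa=-2\pi-\rho_\kappa$. Define
$$w_0=d^2h(z)\psi_{g_0(z)}(z/d),\qquad f_0=-h(z)\rho_{g_0(z)}(z/d).$$
Then $\mathcal M(w_0)=m_2+f_0+O(d)$ in the norm $\|f\|_d=\sup|f|+d^\delta[f]_\delta$.

Let $\mathcal K$ be the convex set of functions supported in the annuli $d/5\le|z-z_j|\le d/4$ that satisfy
$$\|f-f_0\|_d\le d^{1/3},\qquad\Big|\int_{\text{cell}}(f-f_0)\Big|\le d^{5/2}\quad\text{on each lattice cell}.$$
For $f\in\mathcal K$ we solve
$$\mathcal M(w)+Vw=m_2+f.\tag{4.2}$$

The function $f-2\pi h$ is bounded and has cell averages $O(d^{1/2})$. Solving a divergence equation on each cell writes it as a bounded function of size $O(d^{1/2})$ plus the divergence of a field with $C^\delta$ norm $O(d^{1-\delta})$. The inverse function theorem in $C^{1,\delta}$ therefore gives a small solution of (4.2). Schauder estimates for $w-w_0$ then give $\|w-w_0\|_{C^{2,\delta}}\le Cd^{1/3-\delta}$. Hence
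$$\|w\|_{C^1}\le Cd^{1/2},\qquad\|\nabla^2w\|_d\le C.\tag{4.3}$$

These constants do not involve $t$. We next fix $t$ small depending on $S$, and finally take $d$ small.

### 4.3. Attaching one trinoid

Consider $j$ with $|h(z_j)|\ge d$; at the other lattice points we attach nothing. Put $\tau=d^2|h(z_j)|$, so that $d^3\le\tau\le Cd^2$. Let $q=q_j$ be the point of the graph of $w$ over $z_j$.

Place $\tau G$ isometrically in $(T_q\mathbb R^3,g_q)$, with $\Pi_0$ tangent to the graph and $\Pi_2=\ker d\varphi_q$. These planes are uniformly transverse, so $\gamma$ stays in a compact set. Replace $G$ by $-G$ if necessary, and translate it by $O(\tau L)$, so that end $0$ is centered at $q$ and has leading height $d^2h(z_j)\log(r/d)$. Here $r\ge\tau$ is a radial function on $\tau G$.

Let $D_1,D_2$ be the minimal discs through $q$ tangent to $\Pi_1,\Pi_2$. Transplant ends $1,2$ as normal graphs over these discs. Transplant end $0$, on $|z-z_j|\le d/3$, by adding to $w$ its vertical height over the tangent plane at $q$. Patch the ends to the core at radius comparable to $\tau$. All the charts agree to first order at $q$.

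We seek a perturbation that is minimal on the core and on ends $1,2$, and has $\mathcal M$ equal to $\mathcal M(w)$ on end $0$. The prescribed value $\mathcal M(w)$ is cut off to zero at $r\sim\tau$.

Each end's height $u$ satisfies
$$|u|\le C\tau L,\qquad|\nabla u|+r|\nabla^2u|\le C\tau/r,$$
and solves the equation with coefficients frozen at $q$. By (4.3), the initial error, including the patching error, is $O(L^2\tau/r)$. After dilation by $1/\tau$, its norm in $C^{0,\delta}_{\delta-1}$ is $O(\tau L^2)$.

The linearized operator has a uniformly bounded right inverse. To see this, work in the dilated variables.

- On $r\le\tau^{-3/4}$, which includes all of the truncated end $0$, it is $o(1)$-close to the Jacobi operator of $G$. Lemma 6(3) applies there.
- On $r\ge\tau^{-1/4}$ in ends $1,2$, it is $o(1)$-close to the Jacobi operator of the dilated $D_i$. This has a right inverse with the same weights: solve the Dirichlet problem and subtract a Jacobi field with the same $1$-jet at $q$.

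Split the right-hand side at $r\sim\tau^{-1/2}$, solve each part, and cut off the solutions on logarithmic scales. The commutators have norm $O(1/|\log\tau|)$, and a Neumann series removes them.

The nonlinear remainder has Lipschitz constant $O(\tau^{-\delta}R)$ on the ball of radius $R$ in $C^{2,\delta}_{1+\delta}$. Contraction with $R=C\tau L^2$ therefore gives a solution. In the original scale, the correction satisfies
$$|v|\le CL^2\tau^{1-\delta}r^{1+\delta},\tag{4.4}$$
with the corresponding derivative estimates. In particular, property (2) of Lemma 6 persists.

On $|z-z_j|\sim d$, end $0$ is the graph of $w+v_j$, where
$$v_j=d^2h(z_j)\log\big|(z-z_j)/d\big|_{\kappa_j}+O(d^{11/4}),\qquad\kappa_j=g_{w(z_j)}(z_j).$$
This estimate holds in the scaled $C^{2,\delta}$ norm. The error includes (4.4), the $O(\tau^2L/d)$ remainder of the end, and the tilt error $O(\tau L|\nabla w|^2)$.

### 4.4. Matching

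Join each trinoid to the graph of $w$ using $w+\chi((z-z_j)/d)\,v_j$. This changes $\mathcal M$ on the $j$-th cutoff annulus by
$$F_j=h(z_j)\rho_{\kappa_j}(z/d)+O(d^{3/4}).$$
Put $f^*=-\sum F_j$. By (4.3), $\|f^*-f_0\|_d\le Cd^{1/2}$. Since every $\rho_\kappa$ has the same integral, the cell integrals of $f^*-f_0$ are $O(d^{11/4})$. Thus $f^*\in\mathcal K$.

The set $\mathcal K$ is compact in $C^{0,\delta/2}$. The charts and right inverses can be chosen continuously in $w$, and the same contractions with Hölder exponent $\delta/2$ show that $f\mapsto f^*$ is continuous in that topology. Schauder's theorem gives a fixed point.

At the fixed point, the cutoff errors cancel $f$ in (4.2). The resulting immersed surface is therefore minimal near $C$. Cap each of its free ends outside $B_5$ so that it becomes an embedded disc, and smooth away from $C$ if necessary.

We now have a closed immersed surface
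$$T_0\cup E_1\cup\dots\cup E_n .$$
The piece $T_0$ is embedded and has boundary $\bigcup c_j$. The piece $E_j$ is the outer part of the $j$-th trinoid, attached along its waist $c_j$. Number the trinoids so that $\varphi(q_1)\ge\varphi(q_2)\ge\cdots$.

### 4.5. The ordering property

**Claim.** *If $l>j$, then $E_j$ misses $c_l$.*

Let $\mathbf n$ be the Euclidean unit conormal of the graph of $w$ at $q_j$. By Lemma 6(1), each of $\Pi_1,\Pi_2$ is the kernel of $d\varphi_{q_j}+\beta\mathbf n$ for some $|\beta|\le Ct$. Put $\ell(x)=(d\varphi_{q_j}+\beta\mathbf n)(x-q_j)$. For sufficiently small absolute $\vartheta$,
$$|\ell(x)|\le|x-q_j|^2/10\qquad(x\in D_i).\tag{4.5}$$

Let $r=|q_l-q_j|\ge cd$. By (4.3), $|\mathbf n(q_l-q_j)|\le Cr^2$ with $C$ independent of $t$. For small $t$, therefore,
$$\ell(q_l)=\varphi(q_l)-\varphi(q_j)-\tfrac12r^2+O(tr^2)\le-\big(\varphi(q_j)-\varphi(q_l)\big)-\tfrac13r^2.$$
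The circle $c_l$ lies within $Cd^2L$ of $q_l$. By (4.4), points of $E_j$ at this distance from $q_j$ lie within $Cd^2L+o(1)r^2$ of $D_1\cup D_2$. If $E_j$ met $c_l$, then (4.5) would give
$$\varphi(q_j)-\varphi(q_l)+r^2/5\le Cd^2L .$$
This forces $r\le dL$. But then (4.1) and (4.3) give
$$\varphi(q_j)-\varphi(q_l)\ge d^{5/4}-Cd^{3/2}L,$$
a contradiction. The claim is proved.

### 4.6. Making the surface embedded

There are finitely many steps, so we can make each perturbation small enough to preserve the embeddedness and disjointness already obtained.

First apply Lemma 5 to the two capped ends of each $E_j$. This makes $E_j$ embedded. It is orientable, since filling its waist with a small disc gives a closed embedded surface in $\mathbb R^3$.

Suppose inductively that $T_0,E_1,\dots,E_{j-1}$ have been merged into an embedded surface $T_{j-1}$ with boundary $\bigcup_{l\ge j}c_l$. By the claim, $E_j$ misses $c_l$ for $l>j$. By the claim and Lemma 6(2), the surface $T_{j-1}\cup E_j$ has no double point on $c_j$.

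Lemma 5 therefore applies to $T_{j-1}$ and $E_j$, with thin collars of $c_j$ removed. It merges them into an embedded surface $T_j$. The final surface $M'=T_n$ is a $C$-surface.

It remains to locate $M'$. For $x\in D_i\cap C$, (4.5) gives
$$-Ct\le\varphi(x)-\varphi(q_j)\le|x-q_j|^2+Ct .$$
The lower bound shows that, for small $t$, the $E_j$ and all the surgeries stay away from $C\cap Q$. By (4.3) and elliptic regularity, $M'$ approximates $M$ there. The upper bound, together with $S\cap C'\subset\{\varphi\le a_2\}$, gives $M'\cap C\subset U$, provided $C',a_2,t,d$ were chosen close enough to $C,a,0,0$, in that order. ∎

## 5. Proof of Theorem 3

For notation, assume that $\Gamma$ is connected; otherwise do the same along each component. We write normal sections as functions, which does not require two-sidedness. Choose the tubular coordinates so that the metric along $\Gamma$ is
$$dx^2+2\cos\alpha(\sigma)\,dx\,dy+dy^2+d\sigma^2 .$$

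We insert a Scherk tower with slowly varying period. We then solve the minimal surface equation modulo finitely many modes that slide its handles along $\Gamma$, and remove those modes by maximizing area.

### 5.1. Initial surfaces

For the flat metric $da^2+2\cos\alpha\,da\,db+db^2+dz^2$, Scherk's surface $\mathcal S_\alpha$ is
$$\sinh a\sinh b+\cos\alpha\cosh a\cosh b=\cos z .\tag{5.1}$$
Outside a core of bounded radius it has four wings, exponentially asymptotic to half-planes parallel to $\{a=0\}$ or $\{b=0\}$. The planes $z\in\pi\mathbb Z$ cut it into congruent cells. The Gauss map takes each cell conformally onto a hemisphere with four boundary points removed, and $\nu_3=0$ on the cell boundaries.

The horizontal position field has surface divergence $1+\nu_3^2$. So the area per unit height in the cylinder of radius $R$ is $4R-e(\alpha)+o(1)$, where
$$e(\alpha)=\frac1{2\pi}\int_{\text{period}}\nu_3^2>0 .$$

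Let $\Theta:\Gamma\to\mathbb R/2\pi\mathbb Z$ be a diffeomorphism with $k=\Theta'>0$, and let $1/\varepsilon$ be a large integer. Define $M=M_\varepsilon[\Theta]$ near $\Gamma$ by (5.1), with $\alpha=\alpha(\sigma)$ and $(a,b,z)=(kx,ky,\Theta)/\varepsilon$. Cut off the graph functions of the wings at a fixed small distance from $\Gamma$, and let $M=\Sigma$ elsewhere. Since $\Sigma$ is minimal, the area element of a normal graph over it has no linear term. Hence
$$|M_\varepsilon[\Theta]|=|\Sigma|-\varepsilon\int_\Gamma\frac{e(\alpha)}k\,d\sigma+o(\varepsilon),\tag{5.2}$$
uniformly on compact families of $\Theta$.

Now dilate by $1/\varepsilon$. Write $x,y$ for the dilated transverse coordinates and $s=\sigma/\varepsilon$. Let $r\ge1$ be a smooth function on $M$ that equals $|x|$ or $|y|$ on the wings and is comparable to $1/\varepsilon$ outside the tube. Put $\omega=e^{-cr}$ with $c>0$ small. The surface $M$ has uniformly bounded geometry, and
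$$|H|\lesssim\varepsilon\omega+\varepsilon^2,\qquad|A|+|\langle\partial_s,\nu\rangle|\lesssim\omega+\varepsilon,\qquad|\nabla\langle\partial_s,\nu\rangle|\lesssim\omega+\varepsilon^2.\tag{5.3}$$
Let $K_j$ be the cell $j\pi\le z\le(j+1)\pi$ of $M$ in the tube.

### 5.2. Displacements

Fix an auxiliary metric on $N$ that is flat in the tubular coordinates. We use it to differentiate vector fields along $M$ and to displace $M$ by them. Let $\chi=\chi(\varepsilon x,\varepsilon y)$ be a fixed cutoff supported in the tube and equal to $1$ near $\Gamma$.

A *pair* $\xi=(f,Y)$ consists of a function $f(s)$ and a vector field $Y$ along $M$. Its displacement and normal component are
$$Z=F\partial_s+Y,\quad F=\chi f,\qquad v(\xi)=\langle Z,\nu\rangle .$$
Define
$$|\xi|_0^2=\varepsilon^2\!\int f^2ds+\varepsilon^2\!\int_M|Y|^2,\qquad\|\xi\|^2=\int f'^2ds+\int_M|\nabla Y|^2+|\xi|_0^2,$$
$$\|\xi\|_X=\|\xi\|+\|f''\|_{H^1}+\|\nabla^2Y\|_{L^2\cap L^4}.$$
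The last norm controls $\sup(|\nabla Z|+\varepsilon|Z|)$.

We next assign a pair to each function $v$ on $M$. Let $b_j=(b_j^h,b_j^3)\in\mathbb R^2\times\mathbb R$ minimize $\int_{K_j}(v-\langle b,\nu\rangle)^2|A|^2$. Put $v_j=v-\langle b_j,\nu\rangle$ and
$$[v]^2=\sum_j\Big(\int_{K_j}(|\nabla v_j|^2+\omega v_j^2)+|b_{j+1}-b_j|^2\Big)+\int_{M\setminus\text{tube}}|\nabla v|^2 .$$
Interpolate the $b_j$ to a function $b(s)$ by a smooth partition of unity in $z$. With $\eta_r$ a standard mollifier of width $r$, define the *lift* $\xi_v=(f_v,Y_v)$ by
$$f_v=b^3,\qquad B_v=\chi\,(b^h*\eta_r)(s),\qquad Y_v=B_v+\psi_v\nu,$$
where $\psi_v$ is determined by $v(\xi_v)=v$. Write $\|v\|=\|\xi_v\|$ and $\|v\|_X=\|\xi_v\|_X$. Then
$$[v(\xi)]+\varepsilon\|v(\xi)\|_2\lesssim\|\xi\|,\qquad\|v\|\lesssim[v]+\varepsilon\|v\|_2 .\tag{5.4}$$

The first inequality follows from (5.3) and the exponentially weighted Poincaré inequality on adjacent cells, since $b_j$ reproduces constant vectors.

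For the second, let $\nu_\Sigma$ be the normal of the sheet near a wing, and consider
$$\tilde v=v-\langle b,\nu-\nu_\Sigma\rangle=v_j+\langle b_j^h,\nu_\Sigma\rangle+\langle b_j-b,\nu-\nu_\Sigma\rangle .$$
We have $\|\nabla\tilde v\|_2\lesssim[v]+\varepsilon^{1/2}\|b^h\|_2$. The trace of $\tilde v$ at the edge of the core differs from $\langle b^h,\nu_\Sigma\rangle$ by $O([v])$ in $L^2$. The two sheet normals are independent, so the $L^2$ trace inequality, with a small coefficient on the gradient, absorbs the term $\varepsilon^{1/2}\|b^h\|_2$.

Since $\|b'\|_2\lesssim[v]$, the $H^{1/2}$ trace theorem now bounds $b^h$ in $\dot H^{1/2}$, and hence bounds its extension $B_v$. Finally, $\psi_v$ is bounded using the displayed formula and Poincaré's inequality on the cells. This proves (5.4).

### 5.3. Uniform estimates for area

Let $\mathcal A(\xi)$ be the area of the displaced map $\Phi=\exp Z$, minus $|\Sigma|$. We rewrite it to exhibit a cancellation on the wings.

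On each wing, let $\varpi$ be the pullback of the area form of $\Sigma$ by nearest-point projection. Let $\bar Y(s)$ interpolate the averages of $Y$ over the cores of the cells. The straight homotopy from the curve $(0,0,s+f)+\bar Y$ to $\Phi$ gives, by the homotopy formula, a primitive $\varkappa$ of $\Phi^*\varpi$ near the core.

Let $\lambda$ rise from $0$ to $1$ at the start of the wing. After this homotopy, opposite wings join along the curve and project onto $\Sigma$ with degree one. By Stokes' theorem,
$$\mathcal A(\xi)=\int_M\Big(dA_\Phi-\sum_{\text{wings}}d(\lambda\varkappa)\Big),$$
where $d(\lambda\varkappa)$ means $\Phi^*\varpi$ wherever $\lambda=1$. The integrand has the following structure, with uniformly smooth coefficients.

**(i)** Near the core, it is a function of $\nabla Y,\ Y-\bar Y,\ \bar Y',\ f',\ \varepsilon Y,\ \varepsilon f$.

**(ii)** Elsewhere, it is a quadratic form in $(\varepsilon\mathsf t,\nabla\mathsf t)$, where $\mathsf t$ is the signed distance of $\Phi$ from $\Sigma$. Its coefficients depend on $\varepsilon Y,\nabla Y,\varepsilon F,\nabla F$. This uses the minimality of $\Sigma$. Since $\partial_s$ is tangent to $\Sigma$, the vector $(\varepsilon\mathsf t,\nabla\mathsf t)$ is a combination, with such coefficients, of $\varepsilon Y$, $\nabla Y$ and its initial value, which is $O(\omega+\varepsilon)$.

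We have $\|\omega\nabla F\|_2\lesssim\|\xi\|$ and $\|\varepsilon\nabla F\|_2\lesssim\varepsilon^{1/2}\|\xi\|$, and likewise with $\varepsilon F$ in place of $\nabla F$. So every term in the second or third derivative of $\mathcal A$ has two factors controlled in $L^2$, with the remaining factors controlled in $L^\infty$. In particular, $\mathcal B=D^2\mathcal A(0)$ is uniformly bounded for $\|\cdot\|$.

Call $\hat Y$ *slow* if $|\hat Y|\lesssim1$, $|\nabla\hat Y|\lesssim\varepsilon$ and $|\nabla^2\hat Y|\lesssim\varepsilon\omega+\varepsilon^2$. A slow field only changes the $O(\varepsilon)$ terms above. Consequently,
$$\|D^2\mathcal A(\xi)-\mathcal B\|\le C\eta+o(1)\quad\text{if }\|\xi-(0,\hat Y)\|_X\le\eta\ll1,\tag{5.5}$$
where only the $o(1)$ depends on the bounds for $\hat Y$.

**Tangential pairs.** We claim that
$$|\mathcal B(\xi,\tilde\xi)|\lesssim\varepsilon^{1/2}\|\xi\|\|\tilde\xi\|\qquad\text{if }v(\tilde\xi)=0.\tag{5.6}$$
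Reparametrization invariance gives $|\mathcal B(\xi,\tilde\xi)|=|\int H\langle\nabla_{\tilde Z}Z,\nu\rangle|$. On a definite part of each core cell, $|\langle\partial_s,\nu\rangle|$ is bounded below, so $|\tilde f|\lesssim|\tilde Y|$ there. The trace inequality then gives $\|\tilde f\|_2+\|\omega\tilde Y\|_2\lesssim\varepsilon^{-1/2}\|\tilde\xi\|$. Now (5.6) follows from (5.3).

**Limits.** Suppose $\varepsilon\to0$ and $\|v\|$ is bounded. In the original scale, $Y_v$ is bounded in $H^1$ on each wing. By Poincaré's inequality across the core, subsequential limits have a common trace on $\Gamma$. Their normal components define a section $u\in H^1(\Sigma)$, which we call the *limit* of $v$.

If $u=0$, compactness of the trace gives $\varepsilon^{1/2}\|b^h\|_2\to0$. By Rellich's theorem, it follows that $\varepsilon\|Y_v\|_2\to0$.

### 5.4. The first variation and the parameters

Put $P=e(\alpha)/k^2$. We claim that
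$$D\mathcal A(0)(f,0)=\varepsilon\int kP_\sigma f\,ds+O(\varepsilon^{1/2})\|(f,0)\|.\tag{5.7}$$
Taylor expansion gives $H=\varepsilon H_1+O(\varepsilon^2)$, where $H_1$ is periodic and exponentially decaying on $\mathcal S_{\alpha(\sigma)}$, and smooth in $(\sigma,k,k')$. Integrating over each period gives (5.7) with some smooth function $T(\sigma,k,k')$ in place of $kP_\sigma$. The error is $O(\varepsilon\|f'\|_1+\varepsilon^2\|f\|_1)$.

To identify $T$, vary $\Theta$ to $\Theta+t\phi$. The normal velocity is $-\phi\langle\chi\partial_s,\nu\rangle/(k\varepsilon)+O(1)$. The derivative of the undilated area is therefore $-\varepsilon\int T\phi/k\,d\sigma+o(\varepsilon)$, uniformly in small $t$. Integrate in $t$, compare with (5.2), let $\varepsilon\to0$, and differentiate at $t=0$. This gives $T=kP_\sigma$.

Let $\mathcal T$ be the space of trigonometric polynomials on $\Gamma$ of degree at most $m$. Let $\mathcal P$ be the family of $\Theta$ for which $P$ lies in $\mathcal T$, in a small closed ball about its admissible constant value. Thus $\mathcal P$ is the product of a closed ball and the circle of phases. Taking the ball small makes the geometric constants independent of $m$. Define
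$$\Lambda_p(v)=\int kpf_v\,ds,\qquad\mathcal E=\{v:\Lambda_p(v)=0\text{ for all }p\in\mathcal T\}.$$
We project onto $\mathcal E$ along the functions $p\langle\chi\partial_s,\nu\rangle$, $p\in\mathcal T$. Such a function has norm $O(\varepsilon^{1/2}|p|)$ and $f$-component $p+O(\varepsilon|p|)$.

On $\mathcal E$, the main term of (5.7) vanishes, and
$$\varepsilon\|f_v\|_2\le Cm^{-1}\|v\|.\tag{5.8}$$
By (5.3), $D\mathcal A(0)$ is uniformly bounded on $\mathcal E$. Moreover, if bounded $v\in\mathcal E$ have limit $u$, then
$$\limsup|D\mathcal A(0)\xi_v|\lesssim\|u\|_{L^2(\Sigma)}+\|u\|_{L^2(\Gamma)},\tag{5.9}$$
where the last norm includes both sheets.

Given a smooth normal section $u'$ of $\Sigma$, choose a smooth vector field $W$ on $N$ with normal component $u'$ and no $\partial_\sigma$ component on $\Gamma$. Let $v_{u'}$ be the projection of $\langle W,\nu\rangle$ to $\mathcal E$. Since $b_j=W|_\Gamma+O(\varepsilon)$, its lift is $(0,\hat Y)+O_X(\varepsilon^{1/2})$ with $\hat Y$ slow. By (i) and (ii),
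$$\mathcal B(\xi_v,\xi_{v_{u'}})\longrightarrow Q_\Sigma(u,u'),\tag{5.10}$$
where $Q_\Sigma$ is the second variation form of $\Sigma$. The core and all terms containing $f_v$ contribute $O(\varepsilon^{1/2})$.

### 5.5. The linear estimate

**Lemma 7.** *For a sufficiently large fixed $m$ and all small $\varepsilon$,*
$$\|v\|\lesssim\sup_{w\in\mathcal E,\ \|w\|\le1}\mathcal B(\xi_v,\xi_w)\qquad(v\in\mathcal E).$$

*Proof. Step 1: the exact Scherk surface.* Let $v$ be supported in finitely many cells of $\mathcal S_\alpha$. Its second variation is $Q=\sum Q_j$, where $Q_j(v)=\int(|\nabla v|^2-2v^2)$ on the corresponding hemisphere.

The Neumann eigenvalues of the hemisphere are $0,2,2,6,\dots$, and the eigenvalue $2$ belongs to $\nu_1,\nu_2$. For normalized area, $|\nu_3|$ has mean $1/2$ and variance $1/12$.

The function $v_j$ is orthogonal to $\nu_1,\nu_2,\nu_3$. Write $v_j=c+u$ with $u$ of mean zero. Orthogonality to $\nu_3$ gives $c^2\le\|u\|_2^2/3$, while $Q_j(u)\ge4\|u\|_2^2$. Hence
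$$Q_j(v_j)\ge\tfrac56Q_j(u)\gtrsim\|v_j\|_{H^1}^2.$$
By Poincaré's inequality on the half-strips, this also controls $\int_{K_j}\omega v_j^2$.

Put $f_j=b_j^3$, and let $v^0=f_j\nu_3$ on $K_j$. This function is continuous, and
$$Q(v^0)=0,\qquad Q(v-v^0,\cdot)=\sum Q_j(v_j,\cdot).$$
On the common boundary of two cells, $\langle b^h_j-b^h_{j+1},\nu\rangle=v_{j+1}-v_j$. Thus $Q(v-v^0)$ controls every term of $[v]^2$ except $\sum(f_{j+1}-f_j)^2$.

The normal derivative of $v^0$ jumps across that boundary by a fixed nonzero multiple of $f_{j+1}-f_j$. We can therefore choose a bump function $\zeta_j$ there, independent of $v$, with $Q(v^0,\zeta_j)=-(f_{j+1}-f_j)$. Put
$$\zeta=\sum(f_{j+1}-f_j)\zeta_j,\qquad v^-=v^0+\mu\zeta .$$
For a small fixed $\mu>0$,
$$\begin{aligned}Q(v,v-2v^-)&=Q(v-v^-)-Q(v^-)\\&=Q(v-v^0)-2\mu Q(v-v^0,\zeta)+2\mu\sum(f_{j+1}-f_j)^2\\&\ge c[v]^2.\end{aligned}\tag{5.11}$$

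*Step 2: localization.* We can write $v^-=b^3(s)\nu_3+\sum(f_{j+1}-f_j)\tilde\zeta_j$. The $\tilde\zeta_j$ are Lipschitz, decay exponentially, and are supported in adjacent cells. Transplant them to $M$. For a pair $\xi$, use the coefficients of $v(\xi)$ to define
$$\xi^-=\Big(b^3,\ \chi\sum(f_{j+1}-f_j)\tilde\zeta_j\,\nu\Big).$$
For every $\eta>0$ and small $\varepsilon$, we claim the Gårding inequality
$$\mathcal B(\xi,\xi-2\xi^-)-c[v(\xi)]^2\ge-\eta\|\xi\|^2-C_\eta|\xi|_0^2.\tag{5.12}$$

By (i), (ii), and the fact that $b_j$ reproduces constants, the left side is a bounded quadratic form in $f'$ and $\nabla Y$, up to errors of the size allowed on the right. It couples only boundedly many neighboring cells. Its terms containing $f'$, and its terms nonlocal in $r$, carry the weight $\omega$.

On a region of diameter $\kappa/\varepsilon$ centered on $\Gamma$, this form differs by $O(\kappa)+o(1)$ from the corresponding form on a dilate of $\mathcal S_\alpha$. The latter is nonnegative by (5.11). Away from $\Gamma$, its principal part is $(1-c)\int|\nabla\langle Y,\nu\rangle|^2$, and we may assume $c<1$.

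Insert a partition of unity $\sum\chi_i^2=1$ at this scale, depending only on $s$ near $\Gamma$. Its derivatives are $O(\varepsilon/\kappa)$, so the commutators are again errors of the allowed size. Taking $\kappa$ small proves (5.12).

*Step 3: compactness.* Apply (5.12) to $\xi_v$ with $v\in\mathcal E$. The function $v(\xi_v-2\xi_v^-)$ has $f$-component $-f_v+O_{L^2}(\|v\|)$. Its projection $w$ to $\mathcal E$ therefore differs from it by $O(\varepsilon\|v\|)$. By (5.4) and (5.6),
$$\|w\|\lesssim\|v\|,\qquad\mathcal B(\xi_v,\xi_w)\ge c\|v\|^2-C|\xi_v|_0^2,$$
with $c,C$ independent of $m$ for small $\varepsilon$.

If the lemma failed, there would be a sequence with $\varepsilon\to0$, $\|v\|=1$, and the supremum tending to zero. By (5.10), its limit is a Jacobi field on $\Sigma$, hence zero. So $\varepsilon\|Y_v\|_2\to0$. Now (5.8) gives $c\le C/m^2$, which is false for large $m$. ∎

### 5.6. Solving modulo $\mathcal T$

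Put $E(v)w=D\mathcal A(\xi_v)\xi_w$. The first variation formula reads
$$E(v)w=\int_Mh_v\,T_vw,\qquad T_vw=n_v(Z_w)=w+(n_v-\nu)(F_w\partial_s+B_w).$$
Here $n_v$ is the conormal of the displaced surface, pulled back by $d\exp$ and normalized by $n_v(\nu)=1$. The function $h_v$ is a nonvanishing multiple of its mean curvature.

As in (ii), both $h_v$ and $n_v-\nu$ vanish for a pure $\partial_s$ displacement of $\Sigma$. They therefore depend smoothly on $v$, with uniformly bounded derivatives, as maps from the $X$-norm to $L^2\cap L^4$.

The operator $T_v-I$ factors through $w\mapsto(b_j(w))\in\ell^2$, whose adjoint is bounded into $L^2\cap L^\infty$. Also,
$$\|F_w\partial_s+B_w\|_\infty+\varepsilon^{1/2}\|F_w\partial_s+B_w\|_2\lesssim\|(b_j(w))\|_{\ell^2}\lesssim\|w\|_2 .$$
In the setting of (5.5), $n_v-\nu$ is the sum of a term of $L^2$ norm $O(\eta)$ and a pointwise $O(\varepsilon)$ term. Hence
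$$\|T_v^*-I\|_{L^2\to L^2\cap L^\infty}\le C\eta+o(1).\tag{5.13}$$

Regard $E(v)=T_v^*h_v$ as an element of $\mathcal Z=(L^2\cap L^4)/\{\Lambda_p\}$. Give $\mathcal Z$ the sum of its quotient norm and the dual norm of $(\mathcal E,\|\cdot\|)$. We claim that
$$DE(0):(\mathcal E,\|\cdot\|_X)\to\mathcal Z$$
has a uniformly bounded inverse.

Lemma 7 and the symmetry of $\mathcal B$ solve $DE(0)v=q+\Lambda_p$ with $\|v\|$ controlled. Testing with $p\langle\chi\partial_s,\nu\rangle$ gives $\|\Lambda_p\|_{L^2\cap L^4}\lesssim\varepsilon\|v\|+\|q\|_2$. The higher derivatives of $f_v$ and $B_v$ are already controlled by $\|v\|$, and the remaining principal term of the equation is $-\Delta\psi_v$. Interior $L^p$ estimates on unit balls, summed over $M$, and interpolation then bound $\|v\|_X$.

By (5.5) and (5.13), we also have $\|DE(v)-DE(0)\|\le C\eta+o(1)$ in the setting of (5.5).

It remains to find an approximate solution. Let $u_i$ be an orthonormal eigenbasis for $Q_\Sigma$, with eigenvalues $\mu_i\ne0$, and put
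$$v_0=-\sum_{i\le I}\mu_i^{-1}\big(E(0)v_{u_i}\big)\,v_{u_i}.$$
Its lift is slow up to $O_X(\varepsilon^{1/2})$, so $\|E(v_0)\|_{L^2\cap L^4}=O(\varepsilon^{1/2})$. If bounded $w\in\mathcal E$ have limit $u$, then (5.5) and (5.10) give
$$E(v_0)w=E(0)\Big(w-\sum_{i\le I}\langle u,u_i\rangle v_{u_i}\Big)+o(1).$$
By (5.9) and the compactness of $H^1(\Sigma)\to L^2(\Sigma)\oplus L^2(\Gamma)$, the right side is uniformly small for large $I$.

Fix $\eta$ small, then $I$ large, and then take $\varepsilon$ small. Contraction gives a unique $v=v(\Theta)\in\mathcal E$ satisfying
$$\|v-v_0\|_X\le\eta,\qquad E(v)=\Lambda_p\quad\text{for some }p\in\mathcal T.\tag{5.14}$$
By uniqueness and the implicit function theorem, it is a $C^1$ function of $\Theta\in\mathcal P$.

### 5.7. Removing the multiplier

We have $\mathcal A(\xi_v)-\mathcal A(0)=O(1)$, which is $O(\varepsilon^2)$ in the original scale. So the area of the corrected surface still satisfies (5.2).

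The functional $-\int e(\alpha)/k$ is strictly concave on $\{\int k=2\pi\}$, and it is maximal exactly when $P$ is constant. For small $\varepsilon$, the corrected area therefore has an interior maximum on $\mathcal P$. We show that $p=0$ there.

Let $\phi$ be a unit tangent vector to $\mathcal P$, and vary $\Theta$ with velocity $\varepsilon\phi$. Identify nearby initial surfaces by maps that preserve $z$. We can choose their velocity to be $-(\phi/k)\partial_s+O(\varepsilon)$ in the tube and tangential outside it.

First hold the function $v$ fixed. The normal $\nu$ changes at rate $O(\varepsilon)$, and $\langle\partial_s,\nu\rangle$ at rate $O(\varepsilon\omega+\varepsilon^2)$. The sequence $(b_j)$ changes at rate $O(\varepsilon\|v\|_2)=O(1)$ in $\ell^2$. Thus $F_v$ and $B_v$ change at bounded rates.

Differentiate $\langle Z_v,\nu\rangle=v$ and use $\|n_v-\nu\|_2=O(1)$. The velocity of the displaced surface, paired with $n_v$, is then
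$$q=-(\phi/k)\langle\chi\partial_s,\nu\rangle+O_{L^2}(1).$$
By (5.14), its contribution to the derivative of area is $\int h_vq=\Lambda_p(T_v^{-1}q)$.

The variation of $v$ itself contributes $\Lambda_p(\dot v)$. Differentiating the constraint shows that this equals $-\dot\Lambda_p(v)=O(\varepsilon^{-1/2}|p|)$. Since $\|\Lambda_p\|_2\lesssim\varepsilon^{-1/2}|p|$ and $\|q\|_2\lesssim\varepsilon^{-1/2}$, criticality and (5.13) give
$$\Big|\int_\Gamma p\phi\,d\sigma\Big|\le(C\eta+o(1))|p|.\tag{5.15}$$

This pairing is nondegenerate. The tangent vectors to $\mathcal P$ are the $\phi$ with $P\phi'/k\in\mathcal T$. Suppose $p$ is orthogonal to all of them. Taking $\phi=1$ shows that $p=p_1'$ for some $p_1\in\mathcal T$. Add a constant to $p_1$ so that $\int kp_1/P=0$, and take $\phi'=kp_1/P$. Then $\int kp_1^2/P=0$, so $p=0$.

By compactness of $\mathcal P$, (5.15) forces $p=0$ if $\eta$ was chosen small enough. Since $T_v$ is invertible, $h_v=0$. The displaced surface is minimal, and hence smooth.

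Intrinsic and ambient distances on $M$ are uniformly comparable, and $|\nabla Z|+\varepsilon|Z|$ is small. So the displaced surface is embedded. In the original scale, the displacement tends uniformly to zero and has small gradient. Elliptic regularity then gives smooth multiplicity-one convergence away from $\Gamma$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
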